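# ENTIRE CIRCLE PATTERNS WITH PERIODIC COMBINATORICS

Claude

*Autonomous unpublished manuscript*

**Abstract.** A circle pattern on a complex affine torus develops to a spiral, a discrete exponential function. Schramm showed that the square grid also carries a discrete error function. Bobenko and Hoffmann left open whether hexagonal patterns with constant angles carry anything besides spirals. In this paper, we decide the question for every doubly periodic Delaunay circle pattern. Give each edge of the pattern its intersection angle as length. If the limit shape of large balls is not a parallelogram, then every entire pattern with the same combinatorics and angles is a spiral. If it is a parallelogram, then there is a family of other entire patterns depending on infinitely many parameters.

## 1. Introduction

Locally univalent entire functions are plentiful, since every primitive of $\exp g$ with $g$ entire is one. Their counterparts among circle patterns are hard to find. This paper determines when the scarcity is a rigidity phenomenon.

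Take a discrete set of points in $\mathbb C$, called sites, which is invariant under a lattice $\Lambda$. The circumcircles of its Delaunay cells form a circle pattern $\mathcal P_0$. Let $\Gamma$ be the Voronoi decomposition. Its vertices are the centers of the circles, and its faces are strictly convex polygons, one around each site. The ends of an edge $e$ and the two adjacent sites span a kite. The angle $\theta_e\in(0,\pi)$ of this kite at either site is the intersection angle of the two circles.

An *entire pattern* of type $(\Gamma,\theta)$ is a choice of radii $r_v>0$ such that the kites with these sides and the same angles $\theta_e$ have total angle $2\pi$ at every vertex. The kites then develop to an immersed circle pattern in $\mathbb C$. The pattern is a *spiral* if $r_{v+n}/r_v$ is independent of $v$ for each $n\in\Lambda$, that is, if it descends to a complex affine torus. Locally univalent circle packings with a doubly periodic triangulation as nerve are a special case, as explained in the appendix.

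Doyle conjectured that the hexagonal packing admits only spirals. Beardon, Dubejko and Stephenson [1] proved this for coherent packings. Hua and Zhou [7] proved it when the ratios of adjacent radii are bounded below in one lattice direction. For orthogonal patterns on the square grid, Schramm [12] disproved the corresponding statement with a discrete error function. Bobenko and Hoffmann [2] found no such example among hexagonal patterns with constant angles. They left the conjecture open for those patterns, and suggested that the error function is peculiar to the square grid. We address two questions.

**Question 1.** *For which $(\Gamma,\theta)$ is every entire pattern a spiral?*

**Question 2.** *Can a locally univalent packing by tangent circles, with a doubly periodic triangulation as nerve, fail to be a spiral?*

For a closed walk $\gamma$ in $\Gamma/\Lambda$, let $[\gamma]\in\Lambda$ be its homology class and $\theta(\gamma)$ the sum of the angles along it. The *limit shape* is
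$$\mathcal S=\text{convex hull of the vectors }[\gamma]/\theta(\gamma).$$
Simple cycles suffice, so $\mathcal S$ is a centrally symmetric polygon, found by a finite computation. It is the rescaled limit of large balls in $\Gamma$ when $e$ has length $\theta_e$.

**Main Theorem** (Lemma 4.2, Lemma 5.4).

*(i) If $\mathcal S$ is not a parallelogram, then every entire pattern of type $(\Gamma,\theta)$ is a spiral.*

*(ii) If $\mathcal S$ is a parallelogram, then there is a family of entire patterns of this type, indexed by $[0,\frac12]^{\mathbb Z}$, none of which is a spiral and no two of which have proportional radii.*

**Remarks:** 1. Part (i) applies to all hexagonal patterns with constant angles, and settles the case left open in [2]. No bound on the radii is assumed. Doyle's own setting is another instance of (i).

2. Part (ii) applies to packings with the centered square triangulation as nerve. So the answer to Question 2 is yes, and the phenomenon is not confined to the square grid.

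Kojima, Mizushima and Tan [8] let a rigid packing of a closed surface move by giving the surface a projective structure, and studied all the resulting packings as one deformation space, in analogy with hyperbolic Dehn surgery. We use the deformation space of the torus to study patterns which are not periodic. It serves as a space of slopes, and its boundary decides between (i) and (ii). Since radii make sense in the plane, we compute with them rather than with cross ratios.

For (i), we assign to the corners of an entire pattern their osculating spirals. This gives a Gauss map into the deformation space, and we bound its multiplicity. It follows that a pattern which is not a spiral is nearly degenerate at most places far from the origin. Its level lines then produce a quadrilateral inscribed in $\mathcal S$ whose sides all have the largest possible length. Only a parallelogram admits one. For (ii), we assemble an approximate solution from boundary points of the deformation space, one for each row and column, and correct it by a convexity argument.

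In §2 we describe the deformation space. In §3 we compare an entire pattern with all spirals. Parts (i) and (ii) are proved in §4 and §5. The appendix computes the examples.

## 2. The Deformation Space

### 2.1. Preliminaries

Choose a positively oriented basis $n_1,n_2$ of $\Lambda$, with linear coordinates $(x,y)$, and put $B_R=[-R,R]^2$. A face is located at its site. Let $\|\cdot\|$ be the norm with unit ball $\mathcal S$. The letters $c,C$ denote positive constants.

A *form* is a function on oriented edges which changes sign under reversal $e\mapsto\bar e$. An example is $dh_e=h(w)-h(v)$, for $e$ from $v$ to $w$. Sums of quantities independent of orientation count each edge once. A *flow* is a form $\phi$ whose sum over the edges leaving any vertex is zero. We also regard $e$ as a step of a *dual walk*, from the face $F$ on its right to the face $F'$ on its left. A flow has a *stream function* $\psi$ on the faces, with $\psi(F')-\psi(F)=\phi_e$.

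Let $h(v)$ be the logarithm of the ratio of $r_v$ to the corresponding radius in $\mathcal P_0$. For $e$ from $v$ to $w$, the kite angle at $v$ increases from $0$ to $2(\pi-\theta_e)$ as a function of $t=\log(r_w/r_v)$. Its derivative is $\sin\theta_e/(\cosh t-\cos\theta_e)$, see [3]. Let $a_e(dh_e)$ be this angle minus its value in $\mathcal P_0$. Then
$$a_e(0)=0,\qquad a_{\bar e}(-t)=-a_e(t),\qquad c\exp(-|t|)\le a_e'(t)\le C\exp(-|t|). \tag{2.1}$$
The limit $\lambda_e=a_e(+\infty)>0$ is the kite angle of $\mathcal P_0$ at the head of $e$. We call it the *length* of the dual step $e$.

The radii form an entire pattern exactly when $\phi_e=a_e(dh_e)$ is a flow. We then call $h$ a *solution*. A flow is *admissible* if $\phi_e\le\lambda_e$ on all oriented edges, and it *saturates* $e$ if equality holds there. The flow of a solution is admissible and saturates no edge.

A *cell* is a vertex or a face. We orient the edges of a vertex outward and those of a face counterclockwise. A form is *balanced* if on each cell it vanishes identically or takes both signs.

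For two solutions, $d(h-h')$ and $\phi-\phi'$ have the same signs. The first sums to zero on faces and the second on vertices, so both are balanced. Hence $h-h'$ and $\psi-\psi'$ satisfy the maximum principle on finite sets.

### 2.2. The limit shape

**Proposition 2.1.** *$\mathcal S$ is the convex hull of the vectors $[\sigma]/\lambda(\sigma)$, where $\sigma$ ranges over closed dual walks on $\mathbb C/\Lambda$ and $\lambda(\sigma)$ is the length of $\sigma$.*

*Proof:* In both hulls it suffices to use essential simple cycles. Such a cycle, drawn with straight Voronoi or Delaunay edges, has total turning zero.

Let $\gamma$ be such a cycle in $\Gamma/\Lambda$. The angle on its left at a vertex consists of half kite angles of the two edges of $\gamma$, and the angles $\lambda_e$ of the edges arriving from the left. The two half angles belonging to an edge $e$ of $\gamma$ add up to $\pi-\theta_e$. The arriving edges form a closed dual walk $\sigma$ with $[\sigma]=[\gamma]$. Zero turning gives $\lambda(\sigma)=\theta(\gamma)$.

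Conversely, let $\sigma$ be an essential simple dual cycle, with consecutive steps $e,e'$ through a face $F$. The angle on its right at the site of $F$ is
$$\tfrac12(\pi-\lambda_e)+\textstyle\sum\theta+\tfrac12(\pi-\lambda_{e'}),$$
where the sum runs along $\partial F$ from the head of $e$ to the head of $e'$. These boundary arcs form a closed walk $\gamma$ with $[\gamma]=[\sigma]$, and again $\theta(\gamma)=\lambda(\sigma)$. ∎

We record three consequences.

**(a)** Every vertex of $\mathcal S$ is $n/\|n\|$, where $n$ is the class of a simple dual cycle of length $\|n\|$. In particular $n$ is primitive.

**(b)** The shortest dual walk from $F$ to $F'$ has length $\|F'-F\|+O(1)$. For the lower bound, close up the walk on the torus at bounded cost. For the upper bound, follow the cycles of two adjacent vertices of $\mathcal S$ suitable numbers of times.

**(c)** The stream function of a periodic flow satisfies $\psi(F+n)-\psi(F)=\rho(n)$ with $\rho$ linear. A given $\rho$ arises from an admissible periodic flow if and only if $\rho\le\|\cdot\|$. Indeed, this inequality says that the weights $\lambda_e-\rho(F'-F)$ have no negative cycle on the torus, which is the condition for a shortest path potential to exist.

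Define the *flux* of a periodic flow by $q(\phi)=(\rho(n_2),-\rho(n_1))$. Say that $h$ has *slope* $p\in\mathbb R^2$ if $h(v+n_i)=h(v)+p_i$ for $i=1,2$. Summation by parts gives
$$\sum_{e \bmod \Lambda}dh_e\,\phi_e=p\cdot q(\phi). \tag{2.2}$$

### 2.3. Spirals

The parametrization in the next proposition is known. See [8] for the local theory, [11] for packings and [9] for Delaunay patterns. Put $A_e(t)=\int_0^t a_e$.

**Proposition 2.2.** *For each $p$ there is a solution $h^p$ of slope $p$, unique up to a constant. It depends smoothly on $p$, and $|dh^p-dh^{p'}|\le C|p-p'|$. Its flow $\phi^p$ satisfies $q_2(\phi^p)\to\pm\|n_1\|$ as $p_2\to\pm\infty$ with $p_1$ fixed.*

*Proof:* Solutions of slope $p$ are the critical points of $\sum_{e\bmod\Lambda}A_e(dh_e)$. Modulo constants this function is proper and has positive definite Hessian. This gives existence, uniqueness and smoothness.

An edge on which $\phi^p-\phi^{p'}$ is positive lies on a simple cycle $\gamma$ of such edges in $\Gamma/\Lambda$. On that edge, $0<d(h^p-h^{p'})\le(p-p')\cdot[\gamma]$. This is the Lipschitz bound.

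By (c), admissible periodic flows have $|q_2|\le\|n_1\|$, and one of them, $\phi$, has $q_2=\|n_1\|$. Orient the edges so that $dh^p\ge0$. By (2.1) and (2.2),
$$p\cdot\big(q(\phi)-q(\phi^p)\big)\le C\sum dh^p_e\exp(-dh_e^p)\le C.$$
Divide by $p_2$ and let $p_2\to+\infty$. The other sign is treated in the same way. ∎

The $h^p$ are exactly the spirals. By uniqueness, passing to a sublattice of finite index produces no new ones. We write $\psi^p$ for a stream function of $\phi^p$.

### 2.4. Corners

A *corner* $\kappa$ is an incident pair of a vertex and a face. It has two edges $e,e'$, which we orient away from the vertex. Put $\Pi_\kappa(p)=(dh^p_e,dh^p_{e'})$. The sign count below is that of Gortler, Gotsman and Thurston [5].

**Proposition 2.3.** *$\Pi_\kappa$ is a diffeomorphism of $\mathbb R^2$ onto an open set.*

*Proof:* Let $\omega$ be $dh^p-dh^{p'}$ with $p\ne p'$, or the derivative of $dh^p$ in a nonzero direction. It is a nonzero periodic balanced form. We must show that it vanishes on no corner.

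Suppose that it does. By connectedness, it then vanishes on some corner of a cell $z$ on which it is not identically zero. So it takes both signs on the other edges of $z$.

Let $\ell$ be a linear function which is nonconstant on every edge. The form $d\ell$ takes both signs on every cell, and its signs on the two edges of our corner can be prescribed. Thus, for suitable $\ell$ and small $\varepsilon>0$, the form $\omega+\varepsilon\,d\ell$ has no zeros, changes sign at least twice around every cell, and changes sign at least four times around $z$.

However, each corner is a sign change for exactly one of its two cells. By Euler's formula, the torus has exactly twice as many corners as cells. This is a contradiction. ∎

## 3. Comparison with Spirals

Fix a solution $h$, with flow $\phi$ and stream function $\psi$. For $p\in\mathbb R^2$ put
$$f=h-h^p,\qquad b_e(t)=a_e(dh^p_e+t)-a_e(dh^p_e).$$
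Then $b_e(df_e)$ is a flow. For $|p|\le M$ we have
$$c\min(1,|t|)\le|b_e(t)|\le C\min(1,|t|). \tag{3.1}$$
Constants in this section may depend on $M$. Call $p$ *generic* if $df$ has no zeros. By Proposition 2.3, almost every $p$ is generic.

The $k$th *shell* is the union of the faces meeting $B_{k+1}\setminus\operatorname{int}B_k$. It is connected and its number of cells is comparable to $k$. Each cell lies in boundedly many shells.

### 3.1. Tracts

Let $p$ be generic. A *tract* is a component $\Omega$ of the subgraph of $\Gamma$ induced on $\{f>t\}$ or on $\{f<t\}$, for some $t$. Let $u=|f-t|$ on $\Omega$ and $u=0$ elsewhere, and put $m(R)=\max_{B_R}u$.

The next two propositions are modeled on the Denjoy–Carleman–Ahlfors theorem and its version for minimal graphs by Li and Wang [10].

**Proposition 3.1.** *There are $\mu_0,R_0,C$, independent of the tract, with the following property. If $R\ge R_0$ and $\Omega$ has at most $\mu R^2$ vertices in $B_{4R}$, where $\mu\le\mu_0$, then*
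$$m(R)\le C\mu\min\big(R,m(4R)\big).$$

*Proof:* We treat $\{f>t\}$. For $\{f<t\}$, replace $b_e(s)$ by $-b_e(-s)$. Write $b=b_e(du_e)$. The sum of $b$ over the edges leaving any vertex is nonnegative. Hence
$$\sum b\,d\zeta\le0\quad\text{for all finitely supported }\zeta\ge0. \tag{3.2}$$

Let $\tilde u=\min(u,m(R))$. If $m(R)>0$, an infinite ascending path starts at a vertex where this maximum is attained. So every shell between $B_R$ and $B_{2R}$ contains a vertex with $\tilde u=m(R)$. If $\mu_0$ is small, at least half of these shells also contain a vertex with $\tilde u=0$. Therefore
$$\sum_{B_{5R/2}}|d\tilde u|\ge cR\,m(R). \tag{3.3}$$

Take a cutoff $0\le\eta\le1$, equal to $1$ on $B_{5R/2}$ and to $0$ outside $B_{3R}$, with $|d\eta|\le C/R$. At most $C\mu R^2$ edges contribute to the sums below.

First put $\zeta=\eta\tilde u$ in (3.2). We have $b\,d\tilde u\ge\max(0,c|d\tilde u|-c)$ and $|b|\le C$. With (3.3) this gives
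$$cR\,m(R)\le C\mu R^2+C\mu R\,m(R).$$
So $m(R)\le C\mu R$.

It remains to treat the case $T=m(4R)\le R$. Put $\zeta=\eta^2u$ and $I=\sum\overline{\eta^2}\,b\,du$, where the bar denotes the average over the ends of an edge. Since $b^2\le Cb\,du$, (3.2) and the Cauchy–Schwarz inequality give
$$I\le \frac{CT}{R}\sum\bar\eta\,|b|\le CT\sqrt{\mu I}.$$
Thus $I\le C\mu T^2$. By (3.1), $|du|\le C(\sqrt{b\,du}+b\,du)$. So (3.3) yields
$$cR\,m(R)\le C(R\sqrt{\mu I}+I)\le C\mu RT.\qquad∎$$

### 3.2. Saddles

For generic $p$, a cell is a *saddle* if $df$ changes sign at least four times around it.

We extend $f$ piecewise linearly to the plane by coning each face from its site. The value at the site is chosen strictly between the extreme values at the vertices of the face, and different from all the values at these vertices. If the face is a saddle, we choose it just below the lowest local maximum on the boundary, so that this value is crossed at least four times there.

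The extension has no local extrema. Hence every component of $\{f>t\}$ or $\{f<t\}$ in the plane is unbounded and contains a tract.

**Proposition 3.2.** *The number of saddles is bounded uniformly over generic $p$ with $|p|\le M$.*

*Proof:* We first bound the number of pairwise disjoint tracts. Fix $\mu\le\mu_0$ with $C\mu\le1/64$ in Proposition 3.1. Call a tract *thin* at $R$ if it satisfies the hypothesis there. At each large $R$, at most $N_0=C/\mu$ disjoint tracts are not thin.

Suppose there are $2N_0$ disjoint tracts. For each large $j$, one of them is thin at $j/2-O(1)$ or more of the scales $R=4^i$, $i\le j$. At each such scale $m(4R)\ge64\,m(R)$. At the last one we therefore have $m(R)\ge c\,8^j$, and also $m(R)\le R\le4^j$. This is impossible.

Now consider finitely many saddles, regarded as points of the plane. At a saddle $z$, two sectors of $\{f>f(z)\}$ alternate with two sectors of $\{f<f(z)\}$. The first two cannot be joined in $\{f\ge f(z)\}\setminus\{z\}$, since that would enclose a component of $\{f<f(z)\}$. So they lie in distinct components $U_z,U'_z$ of $\{f>f(z)\}$.

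Any two of all these components are nested or disjoint. The minimal ones are pairwise disjoint, so there are fewer than $2N_0$ of them. Assign to $z$ a minimal member in $U_z$ and one in $U_z'$.

If $z\ne z'$ received the same pair and $f(z)\le f(z')$, then $U_{z'}\cup\{z'\}\cup U'_{z'}$ would join $U_z$ to $U'_z$ in the forbidden way. Hence there are at most $4N_0^2$ saddles. ∎

### 3.3. The Gauss map

For a corner $\kappa$, let $G(\kappa)$ be the slope $p$ with $dh=dh^p$ on both edges of $\kappa$. It is unique by Proposition 2.3. If there is no such slope, put $G(\kappa)=\infty$. We apply the classical length–area method to $G$.

**Proposition 3.3.** *If $h$ is not a spiral, then for every $M$ only $o(R^2)$ corners in $B_R$ have $|G|\le M$.*

*Proof:* For finite $G(\kappa)$, put
$$\delta(\kappa)=\min\big(1,\max|G(\kappa')-G(\kappa)|\big),$$
where $\kappa'$ ranges over the corners sharing a cell with $\kappa$. We claim that for every $M$,
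$$\sum_{|G(\kappa)|\le M}\delta(\kappa)^2<\infty. \tag{3.4}$$

Let $z$ be a cell of $\kappa$ at which the maximum is attained. Put $p_0=G(\kappa)$, and let $s$ be the smaller of $1$ and the maximum of $|d(h-h^{p_0})|$ on the edges of $z$. Proposition 2.3 gives $\delta(\kappa)\le Cs$.

The form $d(h-h^{p_0})$ vanishes on $\kappa$. It is at least $cs$ on one other edge of $z$ and at most $-cs$ on another. For a face this holds because its values sum to zero. For a vertex it follows from the flow condition and (3.1).

These two signs persist for $|p-p_0|\le c's$, with $c'$ small. By Proposition 2.3, on a subset of this disk of area at least $c''s^2$, the edges of $\kappa$ acquire the signs which make the four edges alternate. Thus $z$ is a saddle for a set of slopes of area at least $c\,\delta(\kappa)^2$ in $\{|p|\le M+1\}$. Integrating Proposition 3.2 over this disk proves (3.4).

Suppose the proposition fails. Then for arbitrarily large $R$, at least $cR$ shells with index between $cR$ and $2R$ contain a corner with $|G|\le M$. Thicken each of these by a fixed large number of neighboring shells, and sum $\delta$ over its corners with $|G|\le M+1$. By (3.4) and the Cauchy–Schwarz inequality, the total of these sums is $o(R)$. So one of them is $o(1)$.

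By connectedness, $G=p_R+o(1)$ throughout that thickened shell, with $|p_R|\le M$. Hence $h(v+n_i)-h(v)$ has oscillation $o(1)$ on the shell. This function is a difference of two solutions, so the maximum principle extends the estimate to the inside. (Such differences are also the tool of [7].) Letting $R\to\infty$ shows that it is constant for $i=1,2$. So $h$ is a spiral. ∎

**Lemma 3.4.** *If $h$ is not a spiral, then for each $p$ only $o(R^2)$ vertices in $B_R$ have $|f|\le R$.*

*Proof:* Fix $r$ large in terms of $\Gamma$. Call $v$ *$L$-tame* if $|dh|\le L$ on all edges in $v+B_{2r}$. We first show that only $o(R^2)$ vertices in $B_R$ are $L$-tame.

Put $g=h(\cdot+n_i)-h$. The flow $\phi_{e+n_i}-\phi_e$ is bounded and has the sign of $dg_e$. Pairing it with $d(\eta\arctan g)$, where $\eta$ is the cutoff used above, gives
$$\sum_{B_{2R}}(\phi_{e+n_i}-\phi_e)\,d(\arctan g)_e\le CR.$$
All terms are nonnegative. If $v$ is $L$-tame, those in $v+B_r$ are at least $c_L(dg_e)^2$. So for any $\varepsilon>0$, all but $O(R)$ of the $L$-tame vertices satisfy $|dh_{e+n_i}-dh_e|\le\varepsilon$ on $v+B_r$ for $i=1,2$.

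A limit of such local configurations as $\varepsilon\to0$ extends periodically. It sums to zero around faces and satisfies the equation at vertices, so it is $dh^{p'}$ with $|p'|\le CL$. By Proposition 2.3, for small $\varepsilon$ the corners at such a vertex have $|G|\le CL+1$. Proposition 3.3 now gives the claim.

Let $\tilde f$ be $f$ truncated at $\pm2R$. Pairing the flow $b_e(df_e)$ with $d(\eta\tilde f)$ gives $\sum_{B_{2R}}|d\tilde f|\le CR^2$.

If $|f(v)|\le R$ and $v$ is not $L$-tame, then $\tilde f$ has variation at least $\min(R,L-C)$ in a bounded neighborhood of $v$. For $R\ge L$, there are thus at most $CR^2/(L-C)$ such vertices in $B_R$. Let $R\to\infty$ and then $L\to\infty$. ∎

## 4. Rigidity

### 4.1. Level lines

Let $p$ be generic, and let $t$ differ from the values of $f$ at all vertices and sites. Then $\{f=t\}$ is a disjoint union of properly embedded lines. We orient them with the larger values on the right. Each line then defines a dual walk whose steps $e$ have $df_e>0$.

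**Proposition 4.1.** *If $h$ is not a spiral, then there are a generic $p$ and a value $t_0$ such that $\{f>t_0\}$ or $\{f<t_0\}$ is disconnected in the plane.*

*Proof:* The vectors $n$ in (a) span a sublattice of finite index. So for one of them $h(\cdot+n)-h$ is not constant. Then $\chi=\psi(\cdot+n)-\psi$ is not constant either.

Apply (a) to $n$ and to $-n$. Since $\phi$ saturates no edge, $\chi<\|n\|$ at some face and $\chi>-\|n\|$ at some face. By connectedness, there are a dual step $e$ from $F$ to $F'$ and a number $s\in(0,1)$ with
$$\chi(F)\ne\chi(F'),\qquad |(1-s)\chi(F)+s\chi(F')|<\|n\|.$$

Let $e$ run from $v$ to $w$. Let $T_e$ be the coordinate rectangle with opposite vertices
$$\big(f(v),(\psi-\psi^p)(F)\big)\quad\text{and}\quad\big(f(w),(\psi-\psi^p)(F')\big).$$
Mark the combination of these two points with weights $1-s$ and $s$. Do the same for $e+n$.

By Proposition 2.2 with $n_1=n$, the periods of $(h^p,\psi^p)$ along $n$ take every value in $\mathbb R\times(-\|n\|,\|n\|)$. So for some $p$ the two marked points coincide.

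Each rectangle is a point or has its marked point in its interior. They are not both points, because $df_{e+n}\ne df_e$. Hence for a nearby generic $p$ the interiors of $T_e$ and $T_{e+n}$ meet.

Choose a level $t_0$ as above which crosses both edges. Along a level line, $\psi-\psi^p$ increases strictly at every step. Since its intervals at $e$ and $e+n$ overlap, these edges lie on different level lines. The complement of $\{f=t_0\}$ therefore has at least three components, and $f-t_0$ has the same sign on two of them. ∎

### 4.2. The inscribed quadrilateral

**Lemma 4.2.** *If some solution is not a spiral, then $\mathcal S$ is a parallelogram.*

*Proof:* Take $p,t_0$ from Proposition 4.1. We assume that $\{f>t_0\}$ has two components $U_1,U_2$. The other case is symmetric.

A tract in $U_j$ satisfies $m(R)>R/2$ for all large $R$. Indeed, by Lemma 3.4 and Proposition 3.1, there is $R_1$ with $m(R_1/4)>0$ such that
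$$R\ge R_1\ \text{ and }\ m(R)\le R/2\quad\Longrightarrow\quad m(R/4)\le m(R)/64.$$
This implication can be iterated down to scale $R_1$. Starting it at arbitrarily large $R$ would give $m(R_1/4)=0$.

Let $C_1\ge2$ be such that $\mathcal S$ lies in the interior of $B_{C_1}$. By Lemma 3.4, we can choose $L=o(R)$, with $L\to\infty$, such that only $o(LR)$ vertices of $B_{C_1R}$ have $|f|\le C_1R$.

Let $\Delta(t)$ be the sum of $\lambda_e-\phi_e$ over the edges which meet $R\mathcal S$ and on which $f$ increases through $t$. By (2.1), one edge contributes at most $C\,df_e\exp(-df_e)$ to $\int_{t_0}^{t_0+L}\Delta(t)\,dt$. Edges with $df_e>R$ contribute $o(1)$ in total. The other contributing edges have $|f|\le2R$ at their ends. So the integral is $o(LR)$. We can thus fix $t\in(t_0,t_0+L)$, not a value at a vertex or site, with $\Delta(t)=o(R)$.

Each $U_j$ contains a point of $B_{2L}$ at which $f>t$. These points lie in different components $V_1,V_2$ of $\{f>t\}$. Let $\ell_1$ be the boundary line of $V_1$ separating it from $V_2$, and define $\ell_2$ similarly. The segment between the two points contains a subsegment joining $\ell_1$ to $\ell_2$ through the region between these lines.

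From the ends of this subsegment, follow $\ell_j$ backward and forward until it first meets $\partial(R\mathcal S)$, at $X_j$ and $Y_j$. The two arcs are disjoint and each has the other on its left. So $X_1,Y_1,X_2,Y_2$ are in cyclic order.

On $B_{2L}$ we have $\psi=o(R)$. Along any part of either arc, $\psi$ increases by at least the dual length minus $\Delta(t)$. Evaluating $\psi$ on faces containing the four points, the lower bound in (b) gives
$$\psi(Y_j)\ge R-o(R),\qquad \psi(X_i)\le-R+o(R).$$
Admissibility and the upper bound in (b) then give $\|Y_j-X_i\|\ge2R-o(R)$.

Divide by $R$ and pass to a limit. We obtain points $X_1,Y_1,X_2,Y_2$ in cyclic order on $\partial\mathcal S$ with $\|X_i-Y_j\|=2$ for all $i,j$. In particular they are distinct, and $X_i$ and $-Y_j$ lie on a common side of $\mathcal S$.

Suppose $X_1$ and $X_2$ were on one side. Then some $Y_j$ would be interior to that side. So $-Y_j$ would lie only on the opposite side, which misses $X_1$. This is impossible.

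Hence each $-Y_j$ is a vertex of $\mathcal S$, and it is the only vertex in the interior of one of the two boundary arcs from $X_1$ to $X_2$. Since $Y_1\ne Y_2$, both arcs occur. So $\mathcal S$ has at most four vertices, and is a parallelogram. ∎

**Remark:** The last step is a form of the equality case in Gołąb's bound $8$ for the perimeter of a unit circle in its own norm [4].

## 5. Existence for Parallelograms

Assume that $\mathcal S$ is a parallelogram. Passing to a sublattice changes neither $\mathcal S$ nor the spirals, so we may assume that
$$\|(x,y)\|=\beta|x|+\alpha|y|.$$
By (c), the fluxes of admissible periodic flows fill the rectangle $|q_1|\le\alpha$, $|q_2|\le\beta$. Our model is Schramm's example [12], in which $h$ is a multiple of $xy$.

### 5.1. The boundary of the deformation space

We use Hoffman's bound [6]: a point which violates a solvable system of linear equations and inequalities by at most $\delta$ lies within $C\delta$ of a solution, where $C$ depends only on the coefficient matrix.

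**Proposition 5.1.** *The map $p\mapsto\phi^p$ extends continuously to $[-\infty,\infty]^2$. Uniformly in $p_1$,*
$$|\phi^{(p_1,p_2)}-\phi^{(p_1,\pm\infty)}|\le C\exp(-c|p_2|)\qquad(\pm p_2\ge0).$$
*For finite $P$, the flow $\phi^{(P,\pm\infty)}$ has $q_2=\pm\beta$ and $|q_1|<\alpha$, and it determines $P$. The same holds with the coordinates exchanged.*

*Proof:* Let $p_2\ge0$ and $\delta=\beta-q_2(\phi^p)>0$. Since the fluxes fill a rectangle, there is an admissible periodic flow $\phi$ with flux $(q_1(\phi^p),\beta)$. By Hoffman's bound we may take $|\phi-\phi^p|\le C\delta$. With $t_e=|dh^p_e|$, (2.2) gives
$$p_2\delta\le C\sum t_e\min(\delta,\exp(-t_e))\le C\delta\big(1+\log^+(1/\delta)\big).$$
So $\delta\le C\exp(-cp_2)$.

For $p'=p+(0,s)$ with $0\le s\le1$, (2.1) and (2.2) give
$$c\sum(\phi^{p'}-\phi^p)^2\le s\big(q_2(\phi^{p'})-q_2(\phi^p)\big)\le\delta.$$
Summing over unit steps in $p_2$, and arguing likewise for the other sign and coordinate, proves the extension and the estimate.

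Now let $\phi=\phi^{(P,+\infty)}$, and let $\phi'$ be any admissible periodic flow with $q_2=\beta$. For all $Q$,
$$\sum dh^{(P,Q)}_e(\phi_e-\phi'_e)=P\big(q_1(\phi)-q_1(\phi')\big).$$
Let $Q\to\infty$. On an edge which $\phi$ saturates in neither direction, the term tends to $a_e^{-1}(\phi_e)(\phi_e-\phi_e')$. On a saturated edge, it tends to $+\infty$ unless $\phi'_e=\phi_e$. Hence every such $\phi'$ saturates all the edges that $\phi$ does.

If $q_1(\phi)=\pm\alpha$, then $\phi$ saturates the cycle of class $\pm n_2$ given by (a). This contradicts the choice $q_1(\phi')=0$. Finally, choosing $q_1(\phi')\ne q_1(\phi)$ in the limiting identity recovers $P$ from $\phi$. ∎

### 5.2. Barriers

Let $\sigma$ be the cycle of class $-n_1$ given by (a). Its lifts $\sigma_k=\sigma_0+kn_2$ are disjoint. Call the set of vertices between $\sigma_k$ and $\sigma_{k+1}$ *row $k$*. All the flows $\phi^{(P,+\infty)}$ saturate $\sigma$. We may therefore use a different one on the edges incident to each row, and still obtain an admissible flow.

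Fix $\xi\in[0,\frac12]^{\mathbb Z}$ and $s\in\mathbb R$. Using the cycles of classes $-n_1,n_1,n_2,-n_2$ in turn to separate rows or columns, define four admissible flows:
$$\begin{aligned}
\phi_E&=\phi^{(k+s,+\infty)}\ \text{on row }k, &\qquad \phi_W&=\phi^{(k,-\infty)}\ \text{on row }k,\\
\phi_N&=\phi^{(+\infty,k+\xi_k)}\ \text{on column }k, & \phi_S&=\phi^{(-\infty,k)}\ \text{on column }k.
\end{aligned}$$
By Proposition 5.1, their stream functions satisfy
$$\Psi_E,\Psi_W=\alpha|y|\mp\beta x+O(1),\qquad \Psi_N,\Psi_S=\pm\alpha y-\beta|x|+O(1). \tag{5.1}$$

Put $\Psi^+=\min(\Psi_E,\Psi_W)$ and $\Psi^-=\max(\Psi_N,\Psi_S)$. The four rays $\alpha|y|=\beta|x|$ divide the plane into sectors $E,N,W,S$. From now on $r$ denotes the distance to the origin.

**Proposition 5.2.** *For suitable $s$ and additive constants, $\Psi^-<\Psi^+$ everywhere. Within any bounded distance of the rays, $\Psi^+-\Psi^-=O(\exp(-cr))$.*

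*Proof:* Let $\psi_{NE},\psi_{NW},\psi_{SW},\psi_{SE}$ be stream functions for the slopes $(+\infty,+\infty)$, $(+\infty,-\infty)$, $(-\infty,-\infty)$, $(-\infty,+\infty)$. Write $J(P)=q_1(\phi^{(P,+\infty)})$.

The function $\Psi_E-\psi_{NE}$ is a constant $\varepsilon_k$ on $\sigma_k$, and
$$\varepsilon_{k+1}-\varepsilon_k=J(k+s)-\alpha<0.$$

On the faces between $\sigma_k$ and $\sigma_{k+1}$, this function lies in $[\varepsilon_{k+1},\varepsilon_k]$. To see this, compare the spirals of slopes $(k+s,Q)$ and $(Q,Q')$, with $Q'$ chosen so that they have equal $q_2$. The difference of their stream functions is $n_1$-periodic, so the maximum principle applies on the strip modulo $n_1$. Now let $Q\to\infty$. By Proposition 5.1, $Q'\to\infty$ too, and the assertion follows.

The $\varepsilon_k$ converge exponentially as $k\to+\infty$. Call $\Psi_E$ and $\psi_{NE}$ *matched* if the limit is zero. In that case $\Psi_E>\psi_{NE}$ everywhere, and the difference is $O(\exp(-cy))$ for $y\ge0$.

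The same argument applies to each neighboring pair in the cyclic sequence
$$\psi_{NE},\ \Psi_N,\ \psi_{NW},\ \Psi_W,\ \psi_{SW},\ \Psi_S,\ \psi_{SE},\ \Psi_E.$$
When matched, $\Psi_E$ and $\Psi_W$ lie strictly above their neighbors, and $\Psi_N$ and $\Psi_S$ lie strictly below theirs.

We match seven of the pairs by choosing the constants in order. The defect in the eighth is, up to sign, a constant independent of $s$ plus
$$\sum_{k\ge0}\big(J(k+s)-\alpha\big)+\sum_{k<0}\big(J(k+s)+\alpha\big).$$
This is continuous in $s$ and increases by $2\alpha$ when $s$ increases by $1$. So the defect vanishes for some $s$. Both assertions now follow, using (5.1). ∎

Let $\hat\psi$ be the middle one of the three values $\Psi^-,0,\Psi^+$, and let $\hat\phi$ be its flow. Maxima and minima of stream functions preserve admissibility, so $\hat\phi$ is admissible.

Outside a bounded neighborhood of the rays, $\hat\phi$ equals the flow named after the sector. Near a ray, it differs from the flows of both adjacent sectors by $O(\exp(-cr))$.

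### 5.3. An approximate solution

Let $A_e^*$ be the Legendre transform of $A_e$, defined on $[-\lambda_{\bar e},\lambda_e]$, and put
$$D_e(t,\varphi)=A_e(t)+A_e^*(\varphi)-t\varphi\ \ge0.$$
This vanishes when $\varphi=a_e(t)$. By (2.1), the derivative $a_e^{-1}$ of $A_e^*$ has only logarithmic singularities, so $A_e^*$ is Hölder continuous with exponent $1/2$. Hence
$$|D_e(t,\varphi)-D_e(t,\varphi')|\le C(1+|t|)\,|\varphi-\varphi'|^{1/2}. \tag{5.2}$$
Since $a_e'\le C$, we also have
$$D_e(t+t',a_e(t))\le Ct'^2,\qquad D_e(t,\varphi)\ge c\,(a_e(t)-\varphi)^2. \tag{5.3}$$

**Proposition 5.3.** *There is a form $\omega$, with $|\omega_e|\le C(1+r)$, which sums to zero around every face outside a bounded neighborhood of the rays and satisfies $\sum_eD_e(\omega_e,\hat\phi_e)<\infty$.*

*Proof:* Consider the sector $E$, and write $P_k=k+s$. Fix a vertex $v_0$ in row $0$. For $v$ in row $k$ with abscissa $x$, put
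$$Q=(1+|x|+k^4)^{1/4},\qquad p=(P_k,Q),$$
$$h_E(v)=h^p(v)-h^p(v_0+kn_2)+H_k.$$
Here $H_{k+1}-H_k=C_0(1+|k|)$ with $C_0$ large.

By Proposition 2.2, the quantity $h^p(v)-h^p(v_0+kn_2)$ equals $P_kx+O(Q)$. It is Lipschitz in the parameter $Q$, uniformly over $v$ in row $k$ and over $k$.

On an edge inside row $k$ we thus have
$$dh_E=dh^p+O(Q^{-3}),\qquad \phi_E=\phi^p+O(\exp(-cQ)).$$
By (5.2) and (5.3), $D_e(dh_E,\phi_E)\le CQ^{-6}$. This is summable over $x$ and $k$.

On an edge from row $k$ to row $k+1$ with $x\ge-C$, we have $\phi_E=\lambda_e$ and
$$dh_E=(P_{k+1}-P_k)x+O(Q)+C_0(1+|k|).$$
For large $C_0$ this lies between $cr-C$ and $C(1+r)$. By (2.1) and (5.2), $D_e(dh_E,\phi_E)\le C\exp(-cr)$, which is also summable.

We used only that $P_k-k$ is bounded and that $P_{k+1}-P_k\ge\frac12$. So the same construction gives $h_N,h_W,h_S$, with the coordinates exchanged or with $-Q$ in place of $Q$ as appropriate. Define $\omega$ on each edge to be the differential of the function belonging to the sector of its midpoint. By (5.2), replacing the flow of that sector by $\hat\phi$ changes the sum by a finite amount. ∎

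### 5.4. The exact solution

**Lemma 5.4.** *For each $\xi$ there is a solution whose flow satisfies $\sum_e(\phi_e-\hat\phi_e)^2<\infty$. It is not a spiral, and its flow determines $\xi$.*

*Proof:* Exhaust the plane by finite connected unions $K$ of closed faces with connected complement. For each $K$ take $\varepsilon>0$, to be chosen small, and put $\tilde\phi=(1-\varepsilon)\hat\phi$ and $\tilde\psi=(1-\varepsilon)\hat\psi$.

Since $\tilde\phi$ saturates no edge, the function $\sum_{e\subset K}\big(A_e(dh_e)-\tilde\phi_e\,dh_e\big)$ has a minimizer $h$ on the vertices of $K$. Put $\phi=a(dh)$ on the edges of $K$ and $\phi=\tilde\phi$ elsewhere. This is an admissible flow. It has a stream function $\psi$ equal to $\tilde\psi$ on the faces outside $K$.

We first show that for fixed $K$, as $\varepsilon\to0$,
$$\Psi^--o(1)\le\psi\le\Psi^++o(1)\quad\text{on }K. \tag{5.4}$$
This holds on the faces just outside $K$.

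Starting from a face of $K$ on $\sigma_k$, follow $\sigma_k$ backward until it leaves $K$. Since $\Psi_E$ increases at the maximal rate along $\sigma_k$, we get $\psi\le\Psi_E+o(1)$ at the starting face. For the faces of $K$ between $\sigma_k$ and $\sigma_{k+1}$, apply the maximum principle to $\psi-\psi^{(k+s,Q)}$ and let $Q\to\infty$.

The bound by $\Psi_W$ is proved in the same way. So are the lower bounds, following the cycles forward. This proves (5.4).

Next, $\sum dh\,(\tilde\phi-\phi)=0$ and $A^*(\phi)\ge\omega\phi-A(\omega)$. Therefore
$$\sum_{e\subset K}D_e(dh_e,\tilde\phi_e)=\sum_{e\subset K}\big(A_e^*(\tilde\phi_e)-A_e^*(\phi_e)\big)\le\sum_{e\subset K}D_e(\omega_e,\tilde\phi_e)+\sum_{e\subset K}\omega_e(\tilde\phi_e-\phi_e).$$

The last sum equals the sum over the faces of $K$ of $\tilde\psi-\psi$ times the circulation of $\omega$ around the face. Only faces near the rays contribute. There the circulation is $O(1+r)$, and $|\tilde\psi-\psi|\le C\exp(-cr)+o(1)$ by (5.4) and Proposition 5.2. Together with Proposition 5.3, this lets us choose $\varepsilon=\varepsilon(K)\to0$ so that
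$$\sum_{e\subset K}D_e(dh_e,\tilde\phi_e)\le C\quad\text{independently of }K. \tag{5.5}$$

Pass to a subsequence along which every $dh_e$ converges in $[-\infty,\infty]$. If $dh_e\to+\infty$, then (5.5) forces $\hat\phi_e=\lambda_e$, because $A_e(t)\ge\lambda_et-C$ for $t\ge0$.

Suppose there is such an edge. Since $dh$ sums to zero around faces, it extends to a two-sided infinite dual walk of such edges. Along this walk $\hat\psi$ increases by the full length. So the walk has a face $F$ with $\hat\psi(F)=\Psi^+(F)<0$, and a later face $F'$ with $\hat\psi(F')=\Psi^-(F')>0$. The length $l$ between them satisfies
$$l=\Psi^-(F')-\Psi^+(F)<\Psi^-(F')-\Psi^-(F)\le l,$$
which is absurd.

All the limits are therefore finite, and they define a solution on the whole plane. By (5.3), (5.5) and Fatou's lemma, its flow satisfies $\sum(\phi-\hat\phi)^2<\infty$.

In particular, along column $k$ the flow tends to $\phi^{(+\infty,k+\xi_k)}$ as $y\to+\infty$. This limit saturates some edges, so the solution is not a spiral. By Proposition 5.1, the limit determines $\xi_k$. ∎

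Lemmas 4.2 and 5.4 together prove the main theorem.

### 5.5. Concluding remark

We do not claim that Lemma 5.4 produces all the non-spiral patterns. It would be interesting to know whether, for every type with a parallelogram as limit shape, they are classified by the boundary points of the deformation space which they approach along rows and columns.

## 6. Appendix

**Hexagonal patterns with constant angles.** Here $\Gamma$ is the triangular lattice, with edge vectors $\pm n_1,\pm n_2,\pm n_3$, where $n_1+n_2+n_3=0$. The angles $\theta_1,\theta_2,\theta_3\in(0,\pi)$ depend only on the direction and add up to $2\pi$. Equal radii give the pattern $\mathcal P_0$.

The limit shape is the convex hull of the six points $\pm n_i/\theta_i$. We have
$$-\frac{n_3}{\theta_3}=\frac{\theta_1}{\theta_3}\cdot\frac{n_1}{\theta_1}+\frac{\theta_2}{\theta_3}\cdot\frac{n_2}{\theta_2},\qquad \frac{\theta_1+\theta_2}{\theta_3}>1,$$
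and similarly for the other indices. So all six points are vertices. By part (i), every entire hexagonal pattern with constant angles has radii $r_{jn_1+kn_2}=r_0a^jb^k$ for some $r_0,a,b>0$.

**Circle packings.** Let $\tau$ be a doubly periodic simplicial triangulation of the plane. By the Andreev–Thurston theorem it is the nerve of a doubly periodic packing. Take the tangency points as sites. The Delaunay circles are the circles of the packing together with the incircles of the triangles of centers. Thus $\Gamma$ is the incidence graph of the vertices and triangles of $\tau$, and $\theta\equiv\pi/2$.

In any entire pattern of this type, the three kites at a triangle of $\tau$ form the triangle of centers of three mutually tangent circles. So entire patterns are the same as locally univalent packings in $\mathbb C$ with nerve $\tau$. Distances between vertices of $\tau$ are $\pi$ times their combinatorial distances. The main theorem therefore says:

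*All locally univalent packings with nerve $\tau$ are spirals if and only if large combinatorial balls in $\tau$ are not asymptotic to a parallelogram.*

For the hexagonal triangulation the limit shape is a hexagon. Now join the center of each square of the square grid to its four corners. Every edge of the resulting triangulation has $|\Delta x|+|\Delta y|=1$, and the grid edges are parallel to the axes. So the limit shape is a square, and this triangulation carries uncountably many locally univalent packings which are not spirals.
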